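# The Banerjee–Wellner distribution and likelihood ratio confidence bands for monotone functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the law of $\mathbb D$, the universal limit of the likelihood ratio statistic for the value of a monotone function. Its moment generating function is expressed through Airy functions and one linear heat equation. Its tail has the exponential rate of $(2^{2/3}-1)\chi_1^2$, with a correction given by an eigenvalue of that equation. We then prove that the supremum of the likelihood ratio statistic over an interval has a Gumbel limit, both for current status data and for decreasing densities. This gives confidence bands with asymptotically exact coverage, for which only one number has to be estimated. For densities, the band is asymptotically narrower at each fixed point than the band based on the supremum distance, by the factor $(2^{2/3}-1)^{1/3}\approx0.84$.

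## 1. Introduction

A monotone function can be estimated by maximum likelihood without a bandwidth, and a confidence interval for its value at a point can be found by inverting the likelihood ratio (LR) test. Banerjee and Wellner [2] discovered that, in the current status model, the LR statistic has the parameter-free limit
$$\mathbb D=\int\{S(t)^2-S_0(t)^2\}\,dt .$$
Here $S$ is the slope of the greatest convex minorant of $W(t)+t^2$, with $W$ standard two-sided Brownian motion. To get $S_0$, one forms the minorants on the two half-lines separately and truncates their slopes at zero, from above on the left and from below on the right. The same limit was found for monotone response models in [1], and for decreasing densities by Groeneboom and Jongbloed [11].

This theory leaves two questions open. The first, which goes back to [2], is to describe the law of $\mathbb D$ analytically, as Groeneboom [9] did for Chernoff's distribution. As far as we know, it has only been simulated. The second is whether the LR method can give simultaneous confidence bands with exact asymptotic level. The multiscale bands of [5] are valid for all monotone regression functions, but are conservative at smooth strictly monotone ones. The Gumbel limit for the supremum distance in [6] leads to asymptotically exact bands, but these need the derivative of the unknown function, uniformly with relative error $o(1/\log n)$.

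We answer both questions. Throughout,
$$\lambda_0=\frac1{2^{2/3}-1}=1.7024\ldots,\qquad \kappa_0=1+\lambda_0 .$$
Theorem 2.1 gives $Ee^{\lambda\mathbb D/2}$ for $\operatorname{Re}\lambda<\lambda_0$, and Theorem 3.1 gives the tail of $\mathbb D$. Theorem 4.1 gives the limit law of the supremum of the LR statistic, together with the coverage and width of the band. It applies to the following two models, written so that the unknown function $\psi_0$ is nondecreasing.

**Example 1.1** (Decreasing densities). We observe a sample from a decreasing density $f_0$ on $[0,\infty)$, with distribution function $F_0$ and empirical distribution function $\mathbb F_n$. Put
$$\psi_0=-f_0,\quad \mathbb V_n=-\mathbb F_n,\quad \mathbb G_n(s)=G(s)=s,\quad v(a)=-a\quad(a<0).$$

**Example 1.2** (Current status data). We observe i.i.d. pairs $(T_i,\Delta_i)$, where $T_i>0$ has distribution function $G$ and $P(\Delta_i=1\mid T_i)=F_0(T_i)$ for a distribution function $F_0$. Let $\mathbb G_n$ be the empirical distribution function of the $T_i$, and put
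$$\psi_0=F_0,\quad \mathbb V_n(s)=n^{-1}\sum_i\Delta_i1_{\{T_i\le s\}},\quad v(a)=a(1-a)\quad(0<a<1).$$

In both models $g=G'$ and $\hat\psi_n$ is the maximum likelihood estimator (MLE). We write $\ell_n(t,\theta)$ for the ratio of the maximal likelihood to the maximal likelihood under $\psi(t)=\theta$.

We express the LR statistic as an integral over levels. This uses the classical level set description of isotonic estimators [15] and the inverse process of [8]. The law of $\mathbb D$ is then computed from the jump process of [9]. The tail comes from a variational problem with an explicit solution. The passage from tail probabilities to a Gumbel limit uses blocking, as in [6, 12].

## 2. The distribution of $\mathbb D$

Let $B=\sqrt2\,W$ and $X(s)=B(s)+s^2$. Define
$$m_+(a,t)=\min_{s\ge t}\{X(s)-2as\},\qquad m_-(a,t)=\min_{s\le t}\{X(s)-2as\},\qquad Z=m_+-m_- .$$
The function $Z(a,t)$ is nonincreasing in $a$ and nondecreasing in $t$. Put
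$$R(t,\theta)=\max_b\int_\theta^bZ(a,t)\,da,\qquad R(t)=R(t,t).$$
Then $R=R^++R^-$, where
$$R^+(t)=\int_t^\infty Z(a,t)_+\,da,\qquad R^-(t)=\int_{-\infty}^tZ(a,t)_-\,da,$$
and at most one of the two terms is nonzero.

**Lemma 2.1.** *The process $(R^+,R^-)$ is stationary, $R^-(\cdot)$ has the law of $R^+(-\,\cdot)$, and $2R(0)$ has the law of $\mathbb D$.*

*Proof.* The first two statements follow on replacing $B$ by $B(t+\cdot)-B(t)$ and by $B(-\,\cdot)$.

Let $2\hat f$ and $2\hat f_0$ be the analogues of $S$ and $S_0$ for $X$. By Brownian scaling, $\mathbb D$ has the law of $2\int(\hat f^2-\hat f_0^2)$. For $a>0$, the half-lines $\{\hat f>a\}$ and $\{\hat f_0>a\}$ start at minimizers of $X(s)-2as$ over $\mathbb R$ and over $[0,\infty)$, respectively. The minorants touch $X$ at these points and coincide far to the right. Hence
$$2\int\{(\hat f-a)_+-(\hat f_0-a)_+\}=m_+(a,0)-\min\{m_+(a,0),m_-(a,0)\}=Z(a,0)_+ .$$
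Integration over $a>0$ gives $\int\{(\hat f)_+^2-(\hat f_0)_+^2\}=R^+(0)$. The negative parts give $R^-(0)$. ∎

Let $a_1,a_2,\dots$ be the zeros of the Airy function $\mathrm{Ai}$, and put $k(u)=2u\sum_je^{a_ju}$ for $u>0$. By the Hadamard product for $\mathrm{Ai}$,
$$q(z):=\int_0^\infty e^{-zu}k(u)\,du=-2(\log\mathrm{Ai})''(z)=2\frac{\mathrm{Ai}'(z)^2}{\mathrm{Ai}(z)^2}-2z,\qquad\operatorname{Re}z\ge0 .$$
For functions on the imaginary axis we write
$$\langle f\rangle=\frac1{2\pi i}\int_{-i\infty}^{i\infty}\frac{f(z)}{\mathrm{Ai}(z)}\,dz,\qquad\text{and we set}\quad\chi(x)=\langle e^{-xz}\rangle .$$

Let $M(a)=-m_+(a,0)$. Let $\tau(a)$ and $V(a)$ be the last minimizers of $X(s)-2as$ over $[0,\infty)$ and over $\mathbb R$, so that $M'=2\tau$ almost everywhere. We use the following results from [9, Section 3 and Theorem 4.1], rescaled to our normalization; see also [10, Section 2].

* **(G1)** The pair $(\tau(a),M(a))$ has density $e^{am-a^3/3}\varrho_m(t)\chi(t-a)$ for $t,m>0$, where $\varrho_m\ge0$ has Laplace transform $\mathrm{Ai}(z+m)/\mathrm{Ai}(z)$.
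* **(G2)** $V$ is a Markov pure jump process. At time $a$ it jumps from $t$ to $t+u$ with intensity $k(u)\chi(t-a+u)/\chi(t-a)$.
* **(G3)** $\chi>0$, and $\chi(x)\le C(1+x)e^{-x^3/3}$ for $x\ge0$.

Let $\Gamma$ be a compound Poisson process with Lévy density $k$. Its total jump rate is $q(0)$.

**Lemma 2.2.** *Let $a<a'$. Given $(\tau(a),M(a))=(t,m)$, the law of $\tau$ on $[a,a']$ has density*
$$e^{q(0)(a'-a)}\exp\Big\{-\int_a^{a'}(\tau(s)-s)^2ds\Big\}\,\frac{\chi(\tau(a')-a')}{\chi(t-a)}$$
*with respect to the law of $s\mapsto t+\Gamma(s-a)$.*

*Proof.* Given $\tau(a)$, the increments of $X$ after $\tau(a)$ are independent of $M(a)$. For Brownian motion on a compact interval this follows from Denisov's decomposition at the minimum [3]. It persists with drift, because the Cameron–Martin density factorizes. It passes to $[0,\infty)$, because the minimizer over $[0,T]$ is eventually equal to $\tau(a)$.

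These increments and $\tau(a)$ determine $\tau$ on $[a,\infty)$. So the conditional law in question does not change if we also condition on $M(a)>-m_-(a,0)$. On that event $\tau=V$ on $[a,\infty)$, and therefore $\tau$ has the jump intensities (G2).

The Airy equation gives $q/\mathrm{Ai}=(1/\mathrm{Ai})''-z/\mathrm{Ai}$; Riccati identities of this kind also appear in [14]. By Fourier inversion,
$$\int_0^\infty k(u)\chi(x+u)\,du=x^2\chi(x)+\chi'(x).$$
Thus the probability of staying at $t$ during $[s,s']$ is
$$\exp\Big\{-\int_s^{s'}(t-u)^2du\Big\}\frac{\chi(t-s')}{\chi(t-s)}.$$
In the product of these probabilities and the jump intensities, the factors $\chi$ telescope. ∎

The law of $\mathbb D$ is governed by the operators
$$\mathcal H_\kappa=\frac{d^2}{dy^2}+i\kappa y+q(iy),\qquad y\in\mathbb R .$$
Write $z=iy$, and let $P_b^\kappa$ be the solution operator of the heat equation $\partial_bu=\mathcal H_\kappa u$:
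$$P_b^\kappa f(z)=E\Big[f(z+iB(b))\exp\int_0^b\big\{\kappa(z+iB(s))+q(z+iB(s))\big\}ds\Big].$$
Since $|q(iy)|\le q(0)$, this is defined for complex $\kappa$ and preserves the class of functions of at most exponential growth. Finally, put
$$\phi_p(z)=\int_0^\infty e^{p(z+m)}\frac{\mathrm{Ai}(z+m)}{\mathrm{Ai}(z)}\,dm,\qquad Q(b)=\int_0^bZ(a,0)\,da .$$

**Lemma 2.3.** *For $b>0$ and complex $\nu,\lambda$, the expectation $Ee^{\nu Z(b,0)+\lambda Q(b)}$ equals*
$$\begin{aligned}\Phi(b,\nu,\lambda)={}&\exp\big\{b\nu^2+(\lambda-1)b^2\nu+\tfrac13(\lambda-1)(2\lambda-1)b^3\big\}\\&\times\big\langle e^{\nu z}P_b^{1+\lambda}\phi_{-\nu-\lambda b}\big\rangle\,\big\langle P_b^{1-\lambda}\big(e^{-\nu z}\phi_{\nu+(\lambda-1)b}\big)\big\rangle .\end{aligned}\tag{2.1}$$

*Proof.* The expectation is entire in $(\nu,\lambda)$, because $M(a)$ has all exponential moments. So is (2.1), because $|\mathrm{Ai}(iy+m)/\mathrm{Ai}(iy)|\le\mathrm{Ai}(m)/\mathrm{Ai}(0)$ by (G1), and $1/\mathrm{Ai}(iy)$ decays faster than any exponential. We may therefore take $\nu,\lambda$ real.

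With $\xi(s)=x+\Gamma(s)-\kappa s$, define
$$S_L^\kappa f(x)=e^{q(0)L}E\Big[f(\xi(L))\,e^{-\int_0^L\xi^2}\Big].\tag{2.2}$$
For a finite measure $\mu$ write $\hat\mu(z)=\int e^{-zx}\mu(dx)$. Let $Y(s)=y+B(L-s)$ be independent of $\Gamma$. Given $\Gamma$, the expectation of $\exp(i\int\xi\,dY)$ is $\exp(-\int\xi^2)$. Integration by parts gives
$$-iy\xi(L)+i\int_0^L\xi\,dY=-ixY(0)+i\kappa\int_0^LY\,ds-i\int_0^LY\,d\Gamma .$$
Exponentiating, and taking the expectation first over $\Gamma$ and then over $Y$, we obtain
$$\widehat{\mu S_L^\kappa}=P_L^\kappa\hat\mu .\tag{2.3}$$

Let $c$ be an affine function and $p(s)=s+c(s)$, so that $2c\tau-(\tau-s)^2=-(\tau-p)^2+p^2-s^2$. Apply (G1), Lemma 2.2 and (2.3) to $\xi=\tau-p$. The initial measure is the image under $t\mapsto t-p(a)$ of $e^{-a^3/3}\{\int e^{(a+\alpha)m}\varrho_m(t)\,dm\}\,dt$, and the terminal function is $\chi(\xi+c(a'))$. This gives
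$$\begin{aligned}&E\exp\Big\{\alpha M(a)+2\int_a^{a'}c\tau\Big\}\\&\quad=\exp\Big\{-\frac{a'^3}3+\int_a^{a'}p^2\Big\}\Big\langle e^{-c(a')z}P_{a'-a}^{p'}\big(e^{(c(a)-\alpha)z}\phi_{a+\alpha}\big)\Big\rangle .\end{aligned}\tag{2.4}$$

Now $Z(a,0)=\tilde M(-a)-M(a)$, with $\tilde M$ an independent copy of $M$. The required expectation is thus
$$E\exp\Big\{-\nu M(b)-\lambda\int_0^bM\Big\}\cdot E\exp\Big\{\nu M(-b)+\lambda\int_{-b}^0M\Big\}.$$
The first factor is (2.4) on $[0,b]$, with $\alpha=-\nu-\lambda b$ and $c(s)=-\nu-\lambda(b-s)$. The second is (2.4) on $[-b,0]$, with $\alpha=\nu+\lambda b$ and $c(s)=-\lambda s$. Their product is (2.1). ∎

**Theorem 2.1.** *For $\operatorname{Re}\lambda<\lambda_0$, with $\Phi$ given by (2.1),*
$$Ee^{\lambda\mathbb D/2}=1+\frac{\lambda}{\pi i}\int_0^\infty\Big\{\int_{1-i\infty}^{1+i\infty}\Phi(b,\nu,\lambda)\,\frac{d\nu}{\nu^2}\Big\}\,db .$$
*Moreover,*
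$$E\,\mathbb D=4\int_0^\infty s\,e^{-s^3/3}\chi(-s)\,ds .$$

*Proof.* We have $e^{\lambda R^+(0)}-1=\lambda\int_0^\infty Z(b,0)_+e^{\lambda Q(b)}db$. So Lemma 2.1 gives
$$Ee^{\lambda\mathbb D/2}=1+2\lambda\int_0^\infty E\big[Z(b,0)_+e^{\lambda Q(b)}\big]db .$$
Fubini's theorem is justified by the tail bound in Lemma 3.2, whose proof does not use the present theorem. Now insert $x_+=(2\pi i)^{-1}\int_{1-i\infty}^{1+i\infty}e^{\nu x}\nu^{-2}d\nu$ and use Lemma 2.3.

For the mean, (G1) gives $E\tau(s)-s=-e^{-s^3/3}\langle\phi_s'\rangle$. We have $\phi_s'+\phi_s\mathrm{Ai}'/\mathrm{Ai}=-e^{sz}$, and integration by parts shows that the two terms on the left have the same value of $\langle\cdot\rangle$. Hence $E\tau(s)-s=\frac12e^{-s^3/3}\chi(-s)$. The formula follows from
$$Z(a,0)_+=2\int_a^\infty\{\tau(s)-V(s)\}\,ds,\qquad EV(s)=s,\qquad E\,\mathbb D=4ER^+(0).\qquad∎$$

## 3. The tail of the distribution

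In this section $\lambda=\lambda_0$ and $\kappa=\kappa_0$. The equation $\kappa^3=4\lambda^3$ is equivalent to
$$3\kappa(\lambda-1)^2=4.\tag{3.1}$$

Let $\mathcal C$ be the space of continuous functions $w$ on $\mathbb R$ with $w(0)=0$ and $w(s)=o(|s|)$ at infinity, with norm $\|w\|=\sup|w(s)|/(1+|s|)$. We write $R(t;w)$, and so on, when $B$ is replaced by $w$. Put $r=x^{1/3}$ and $w_x=r^{-2}B(r\,\cdot)$. Then $w_x$ has the law of $x^{-1/2}B$, and
$$Z(ra,rt)=r^2Z(a,t;w_x),\qquad R(rt,r\theta)=xR(t,\theta;w_x).\tag{3.2}$$
By Schilder's theorem [4, Section 1.3], $w_x$ satisfies the large deviation principle in $\mathcal C$ with speed $x$ and rate function $\mathcal I(w)=\frac14\int w'^2$, which has compact level sets.

Define $R_\Lambda$ like $R$, with the minima restricted to $|s-t|\le3\Lambda$ and the maximum to $|b-t|\le\Lambda$. For each $\rho$ there is a $K$ such that
$$R(t,\theta;w)=R_\Lambda(t,\theta;w)\quad\text{if }\|w\|\le\rho,\ 0\le t\le1,\ \Lambda\ge K,\ |\theta-t|\le\Lambda.\tag{3.3}$$
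Indeed, the increment of $w(s)+s^2-2as$ from $t$ to $s$ differs from $(s-t)^2-2(a-t)(s-t)$ by at most $\rho(4+|s-t|)$. For large $\Lambda$ this confines the minimizers and gives $Z(t-\Lambda,t;w)>0>Z(t+\Lambda,t;w)$. It also shows that $Z$, $R$ and $R^\pm$ are jointly continuous, and Lipschitz in $w$ on bounded sets.

For $b>0$ put $\sigma=(\lambda-1)b/2$, and define $h_b\in\mathcal C$ by
$$h_b'(s)=2\lambda b\,1_{(-\sigma,0)}(s)+\frac{2\lambda}{\kappa}(b-s)1_{(0,b)}(s).$$
Let $b_0=\kappa^{2/3}/\lambda$ and $h=h_{b_0}$.

**Lemma 3.1.** *We have $\lambda R^+(0;w)\le\mathcal I(w)$, with equality if and only if $w=0$ or $w=h_b$ for some $b>0$. Moreover, $R^+(0;h_b)=Q(b;h_b)=(b/b_0)^3$.*

*Proof.* Let $\mathcal I(w)<\infty$ and $b>0$. Write $Q(b)=A_--A_+$, where $A_\pm=-\int_0^bm_\pm(a,0)\,da$. Bounding $m_+(a,0)$ by the value at $s(a)=(\kappa a-\lambda b)_+$ gives
$$A_+\ge A_+^0:=\frac{(1+2\lambda)b^3}{3\kappa^2}-\frac1\kappa\int_0^bw .$$
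Completing the square, we get
$$\lambda A_++\frac14\int_0^\infty w'^2\ge\frac{\lambda b^3}{3\kappa}+\frac14\int_0^\infty(w'-h_b')^2.\tag{3.4}$$

For $s<0$, the levels $a\in[0,b]$ at which $m_-(a,0)$ is attained to the left of $s$ form an initial interval. Denote its length by $\vartheta(s)$. Then $A_-=\int_{-\infty}^0\{\vartheta(2s+w')-\vartheta^2\}\,ds$, and
$$\lambda A_--\frac14\int_{-\infty}^0w'^2=-\frac14\int_{-\infty}^0(w'-2\lambda\vartheta)^2+\lambda\int_{-\infty}^0\{2s\vartheta+(\lambda-1)\vartheta^2\}\,ds\le\lambda b\sigma^2.\tag{3.5}$$
The inequality holds because the last integrand is strictly convex in $\vartheta\in[0,b]$. For $s\ne-\sigma$ its only maximizer is $b1_{\{s>-\sigma\}}$.

By (3.1), $b\sigma^2=b^3/(3\kappa)$. So (3.4) and (3.5) give $\lambda Q(b)\le\mathcal I(w)$, and equality forces $w=h_b$.

Conversely, let $w=h_b$. Then $w(s)+s^2$ is convex on $[0,\infty)$ and $m_+(a,0)$ is attained at $s(a)$, so $A_+=A_+^0$. For every $w$,
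$$A_-\ge A_-^0:=-bw(-\sigma)-b\sigma^2-b^2\sigma .$$
Hence equality holds in (3.4) and (3.5). Finally, $\mathcal I(h_b)=\lambda^2b^2\sigma+\lambda^2b^3/(3\kappa^2)=\lambda^4b^3/\kappa^2$, by (3.1). ∎

For $w=h$ and $0\le a<\kappa b_0/2$, the minimum $m_-(a,0)$ is attained only at $-\sigma_0=-(\lambda-1)b_0/2$. The minimizer in $m_+(a,0)$ is also unique. Consequently $Z(a,0;h)$ is positive for $a<b_0$ and negative for $a>b_0$, and
$$z_0:=Z(0,0;h)=\tfrac14(\lambda-1)(3\lambda+1)b_0^2 .$$

Write $h^t=h(\cdot-t)-h(-t)$. Call a family of events *negligible* if its probabilities are $O(e^{-(\lambda+\eta)x})$ for some $\eta>0$.

**Lemma 3.2.** *As $x\to\infty$, $P\{R^+(0)>x\}=e^{-\lambda x+o(x)}$. For fixed $L\ge0$, $\delta>0$ and $y\in\mathbb R$, the following events are negligible.*

1. *$R^+$ reaches $x+y$ on $[0,Lr]$, and $w_x$ lies outside a given open set containing $\{h^t:0\le t\le L\}$.*
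2. *Both $R^+$ and $R^-$ reach $x+y$ on $[0,Lr]$.*
3. *$R^+\ge x+y$ at two points of $[0,Lr]$ at distance at least $\delta r$.*
4. *$R^+(t)\ge x+y$ and $Z(t,t)\ge(z_0+\delta)r^2$ for some $t\in[0,Lr]$.*

*Proof.* The first statement follows from (3.2), Schilder's theorem and Lemma 3.1.

For large $x$, each listed event implies $w_x\in E_\eta$, where $E_\eta$ is the closed set given by the rescaled condition at level $1-\eta$. By Lemma 3.1, the only path with $\mathcal I\le\lambda$ and $R^+(t)\ge1$ is $h^t$. These paths are distinct and nondecreasing, whereas their analogues for $R^-$ are nonincreasing. So $E_0=\bigcap_{\eta>0}E_\eta$ contains no path with $\mathcal I\le\lambda$. By compactness of the level sets, $\inf_{E_\eta}\mathcal I>\lambda$ for small $\eta$. ∎

A Gumbel limit requires ratios of tail probabilities, which the large deviation principle does not give. We obtain them by shifting the Brownian path in the direction $h$. Let
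$$p(x,T)=P\Big\{\sup_{[0,T]}R>x\Big\},\qquad\pi(x)=p(x,r)/r .$$

**Lemma 3.3.** *For fixed $L>0$ and $y\in\mathbb R$, as $x\to\infty$,*
$$p(x+y,Lr)\sim Lr\,e^{-\lambda y}\pi(x),\qquad p(x+y,0)\sim e^{-\lambda y}p(x,0),\tag{3.6}$$
*and*
$$r^{-1}p(x,0)\le\pi(x)\le\{\lambda z_0+o(1)\}\,r^2p(x,0).\tag{3.7}$$

*Proof.* Define $p^+$ like $p$, with $R^+$ in place of $R$. By Lemmas 2.1 and 3.2(2), $p\sim2p^+$ in the cases considered.

We first show that
$$\frac{R^+(t;w+\zeta h)-R^+(t;w)}{\zeta}\to2\qquad\text{as }(t,w,\zeta)\to(0,h,0).\tag{3.8}$$
The difference quotient of $m_\pm(a,t)$ lies between the values of $h$ at minimizers for $w$ and for $w+\zeta h$. For $0<a<b_0$ these minimizers converge to the unique ones for $h$. For $a>b_0$, $Z(a,t)_+$ eventually vanishes for both paths. The quotients are bounded, and only a bounded range of $a$ contributes. By dominated convergence the limit is
$$\int_0^{b_0}\{h(s(a))-h(-\sigma_0)\}\,da=2\mathcal I(h)/\lambda=2.$$

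Let $H(w)=\frac12\int h'\,dw$. This is a continuous linear functional on $\mathcal C$, with $H(h)=2\lambda$. Let $F(w)=\sup_{0\le t\le\varepsilon}R^+(t;w)$, and fix $\delta\in(0,1)$. By (3.8) there is an open neighbourhood $U$ of $h$ such that, for all small $\varepsilon\ge0$ and small $|\zeta|$,
$$|F(w+\zeta h)-F(w)-2\zeta|\le\delta|\zeta|,\qquad|H(w)-2\lambda|\le\delta\qquad(w\in U).$$
For small $\varepsilon$, $U$ also contains $h^t$ for $0\le t\le\varepsilon$.

For real $u$ let $\mathcal E_u=\{F(w_x-uh/x)>1\}$. The Cameron–Martin formula gives
$$P(\mathcal E_u)=E\big[1_{\mathcal E_0}\exp\{-uH(w_x)-\lambda u^2/x\}\big].$$
Every moment of the exponential is bounded in $x$. By Hölder's inequality and Lemma 3.2(1), we may restrict the expectation to $w_x\in U$. So all limit points of $P(\mathcal E_u)/P(\mathcal E_0)$ lie between the numbers $e^{-2\lambda u\pm\delta|u|}$.

The event $\mathcal E_u\cap\{w_x\notin U\}$ is also negligible, since $F$ is Lipschitz on balls and $\{\|w_x\|>\rho\}$ is negligible for large $\rho$. Hence, up to negligible events,
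$$\{xF(w_x)>x+2u+\delta|u|\}\subset\mathcal E_u\subset\{xF(w_x)>x+2u-\delta|u|\}.$$
Choosing $u$ with $2u\pm\delta|u|=y$, we conclude that
$$\lim_{\varepsilon\downarrow0}\limsup_{x\to\infty}\Big|\frac{p^+(x+y,\varepsilon r)}{p^+(x,\varepsilon r)}-e^{-\lambda y}\Big|=0.\tag{3.9}$$
Taking $\varepsilon=0$ in the same argument proves the second part of (3.6).

The interval $[0,L]$ is covered by at most $L/\varepsilon+1$ closed intervals of length $\varepsilon$, and contains at least $L/\varepsilon-1$ disjoint ones. Stationarity, Bonferroni's inequality and Lemma 3.2(3) give
$$L/\varepsilon-1-o(1)\le\frac{p^+(x+y,Lr)}{p^+(x+y,\varepsilon r)}\le L/\varepsilon+1 .$$
Together with (3.9), this proves the first part of (3.6).

The lower bound in (3.7) is trivial. For the upper bound, note that $R^+(t')\ge R^+(t)-(t'-t)Z(t,t)_+$ for $t'>t$, by the monotonicity of $Z$. Let $y>0$, and suppose that $R^+$ exceeds $x$ on $[0,r]$. Outside the events of Lemma 3.2(3) and (4), it then descends from $x$ to $x-y$ before time $(1+\delta)r$, at speed at most $(z_0+\delta)r^2$. Taking the expectation of the time spent between these levels, we get
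$$\frac{y\,p^+(x,r)\{1-o(1)\}}{(z_0+\delta)r^2}\le(1+\delta)r\{p^+(x-y,0)-p^+(x,0)\}.$$
Now use (3.6) and let $y,\delta\downarrow0$. ∎

The next result is proved in Appendix A.

**Theorem 3.1.** *The operator $\mathcal H_{\kappa_0}$ on $L^2(\mathbb R)$ has a largest real eigenvalue $-\gamma$, and $\gamma>0$. As $x\to\infty$,*
$$\log P\{\mathbb D>2x\}=-\lambda_0x-\frac{\gamma}{\lambda_0}\Big(\frac x{\kappa_0}\Big)^{1/3}+o(x^{1/3}).$$

**Remark 3.1.** In particular, the half-plane in Theorem 2.1 is the largest open one on which the moment generating function exists.

## 4. Confidence bands for the two models

Let $I\subset(0,\infty)$ be a compact interval of positive length. We assume:

**(C)** On an open interval containing $I$, the derivatives $\psi_0'$ and $g$ exist, are strictly positive and are Hölder continuous.

Put $\delta_n=(\log n/n)^{1/3}$ and $C_n(a,s)=\mathbb V_n(s)-a\mathbb G_n(s)$. The sample versions of $Z$ and $R$ are
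$$Z_n(a,t)=\inf_{s\ge t}C_n(a,s)-\inf_{0\le s<t}C_n(a,s),\qquad R_n(t,\theta)=n\sup_b\int_\theta^b\frac{Z_n(a,t)}{v(a)}\,da .$$

**Lemma 4.1.** *Assume (C). There are constants $c,C>0$ and a compact interval $I'$, with $I$ in its interior, such that the following holds with probability tending to one, for all $t\in I$ and $a,\theta\in\psi_0(I')$. Write $s_a=\psi_0^{-1}(a)$.*

1. *The two infima in $Z_n(a,t)$ may be restricted to within $C\delta_n$ of $t\vee s_a$ and $t\wedge s_a$, respectively, and $|Z_n(a,t)|\le C\{(t-s_a)^2+\delta_n^2\}$.*
2. *The supremum in $R_n$ is attained at $b=\hat\psi_n(t)$, and $|\hat\psi_n(t)-\psi_0(t)|\le C\delta_n$.*
3. *$\log\ell_n(t,\theta)\ge R_n(t,\theta)\ge cn|\theta-\psi_0(t)|^3-C\log n$.*
4. *$\log\ell_n(t,\theta)=R_n(t,\theta)+o(1)$, uniformly for $\theta-\psi_0(t)=O(\delta_n)$.*

*Proof.* In Example 1.2 let $\mathcal L$ be the log likelihood. In Example 1.1 let $\mathcal L=n\int\log f\,d\mathbb F_n-n\int f$, where $f=-\psi$ may have any total mass. Rescaling $f$ to mass one does not decrease $\mathcal L$, so the maximizer is still the MLE.

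Regard $C_n(a,\cdot)$ as a signed measure. In both models, Fubini's theorem gives, for monotone functions at which $\mathcal L$ is finite,
$$\mathcal L(\psi_1)-\mathcal L(\psi_2)=n\int\frac{C_n(a,\{\psi_2\le a\})-C_n(a,\{\psi_1\le a\})}{v(a)}\,da .$$
The sets $\{\psi\le a\}$ are initial intervals. The constraint $\psi(t)=\theta$ says that they contain $t$ exactly when $a\ge\theta$. With or without the constraint, we can minimize $C_n(a,\cdot)$ for each $a$ separately, since the minimizing intervals can be chosen increasing in $a$. Thus $Z_n(\cdot,t)$ changes sign at $\hat\psi_n(t)$, and the constraint lowers the maximum of $\mathcal L$ by exactly $R_n(t,\theta)$. Hence $\log\ell_n=R_n$ in Example 1.2, and $\log\ell_n\ge R_n$ in Example 1.1.

By Bernstein's inequality and a grid argument, with probability tending to one the centred increments of $\mathbb V_n$ and $\mathbb G_n$ over every interval of probability $P$ are at most $C\{(P\log n/n)^{1/2}+\log n/n\}$. The mean of $C_n(a,s)$ is $\int_0^s(\psi_0-a)\,dG$. It decreases up to $s_a$ and increases afterwards, and near $I$ its derivative is of exact order $s-s_a$. Comparing the mean with the fluctuations gives (1), and also
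$$\operatorname{sign}(t-s_a)Z_n(a,t)\ge c(t-s_a)^2-C\delta_n^2 .$$
This implies (2) and (3).

It remains to prove (4) for densities. Let $f_\theta$ be the constrained maximizer of $\mathcal L$, and let $\mu(\theta)$ be its mass. The mass is the integral of the lengths of the level sets, so it is continuous in $\theta$. These sets differ from those of the MLE only for $a$ between $\theta$ and $\hat\psi_n(t)$, and then by a length $O(\delta_n)$. So $\mu(\theta)=1+O(\delta_n^2)$, and there is a $\theta'=\theta+O(\delta_n^2)$ with $\theta'/\mu(\theta')=\theta$. The density $f_{\theta'}/\mu(\theta')$ satisfies the constraint $\psi(t)=\theta$. Therefore
$$\log\ell_n(t,\theta)\le R_n(t,\theta')=R_n(t,\theta)+O(n\delta_n^4),$$
and $n\delta_n^4\to0$. ∎

The model will enter the limit theorem only through the number
$$N_n=\int_I\Big\{\frac{n\,g(t)\psi_0'(t)^2}{2v(\psi_0(t))}\Big\}^{1/3}dt,$$
which is the length of $I$ in the local time scale of the process $R$. To estimate it, divide $I$ into $\lceil\log n\rceil$ equal cells with endpoints $s_j$, and put
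$$\hat N_n=\sum_j\Big[\frac{n\{\mathbb G_n(s_j)-\mathbb G_n(s_{j-1})\}\{\hat\psi_n(s_j)-\hat\psi_n(s_{j-1})\}^2}{2v(\hat\psi_n(s_j))}\Big]^{1/3}.$$
By Lemma 4.1(2) and convergence of Riemann sums, $\hat N_n/N_n\to1$ in probability. Any estimator with this property can be used below; no rate is needed.

Let $d_\alpha(N)$ be the $(1-\alpha)$-quantile of $\sup_{[0,N]}2R$, and let $\beta(N)$ be its $e^{-1}$-quantile. These functions do not depend on the model. The *LR band* with critical value $u$ consists of the intervals
$$\{\theta:2\log\ell_n(t,\theta)\le u\},\qquad t\in I .$$
The following theorem is proved in Appendix B.

**Theorem 4.1.** *Assume (C) in Example 1.1 or 1.2, and let $0<\alpha<1$.*

*(i) For all real $y$,*
$$P\Big\{\sup_{t\in I}2\log\ell_n(t,\psi_0(t))\le\beta(N_n)+\frac{2y}{\lambda_0}\Big\}\to\exp(-e^{-y}).$$
*The centring satisfies*
$$\beta(N)=\frac2{\lambda_0}\log N-\frac{2\gamma+o(1)}{\lambda_0^2}\Big(\frac{\log N}{\lambda_0\kappa_0}\Big)^{1/3}.$$

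*(ii) The LR band with critical value $d_\alpha(\hat N_n)$ covers $\psi_0$ on all of $I$ with probability tending to $1-\alpha$. With the critical value*
$$\sup\big\{u>0:\tfrac32\hat N_n\,u^{2/3}P(\mathbb D>u)\ge-\log(1-\alpha)\big\},\tag{4.1}$$
*the lower limit of the coverage is at least $1-\alpha$.*

*(iii) For either critical value, the maximal width of the band is $O_p(\delta_n)$. At each fixed $t\in I$ its endpoints are*
$$\psi_0(t)\pm\{1+o_p(1)\}\Big\{\frac{2v(\psi_0(t))\psi_0'(t)\log n}{\lambda_0\,g(t)\,n}\Big\}^{1/3}.$$

**Remark 4.1.** For a decreasing density, the band given by Theorem 2.2 of [6] has half-width asymptotic to $\{2f_0(t)|f_0'(t)|\log n/n\}^{1/3}$, even when the nuisance functions are known. The LR band has the same limiting coverage, and at each fixed point it is narrower by the factor $\lambda_0^{-1/3}\approx0.84$. To first order, the supremum distance band needs about 70% more observations to reach the same width.

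## 5. Computational aspects and concluding remarks

The LR band consists of pointwise LR intervals with a larger critical value, so it can be computed with the methods of [2, 11]. The function $d_\alpha(N)$ can be tabulated once for both models. The conservative value (4.1) needs only the law of $\mathbb D$, whose characteristic function is given by Theorem 2.1.

The only ingredient of (2.1) that is not an explicit integral is $P_b^\kappa$. Without the term $q$, its kernel is
$$(4\pi b)^{-1/2}\exp\Big\{-\frac{(y-y')^2}{4b}+\frac{i\kappa b(y+y')}2-\frac{\kappa^2b^3}{12}\Big\}.$$
Since $q$ is bounded, expansion in powers of $q$ gives a convergent series of explicit integrals. We have no closed form for $\gamma$, and we have not computed tables.

The coverage statements concern a fixed function satisfying (C). Unlike those of [5], they are not claimed to hold uniformly over all monotone functions. The second term of $\beta(N)$ suggests that the limiting width ratio in Remark 4.1 is approached slowly.

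## 6. Appendix A

*Proof of Theorem 3.1.* We use $A_\pm$ and $A_\pm^0$ from the proof of Lemma 3.1, with $w=B$.

**Step 1: the eigenvalue.** For $\kappa>0$, (2.2) is a positive, strongly continuous semigroup on $C_0(\mathbb R)$. Its generator is
$$f\mapsto-\kappa f'-x^2f+\mathcal Kf,\qquad\mathcal Kf=\int_0^\infty k(u)f(\cdot+u)\,du .$$
For nonzero $f\ge0$ with compact support, $S_L^\kappa f$ is strictly positive on any given compact set once $L$ is large. So the semigroup is irreducible and its growth bound is finite.

The contribution $S_L^\circ$ of paths without jumps is a weighted shift of norm $e^{-\kappa^2L^3/12}$. The remainder $\int_0^LS_s^\circ\mathcal KS^\kappa_{L-s}\,ds$ is compact, by the Arzelà–Ascoli theorem. Indeed, $\mathcal K$ maps the unit ball into a uniformly equicontinuous set, and the weight in $S_s^\circ$ vanishes at infinity for $s>0$. Thus the essential growth bound is $-\infty$.

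The Perron–Frobenius theorem for quasi-compact irreducible positive semigroups [7, Section VI.3] now gives a real number $\gamma$, a strictly positive eigenfunction $e_0$ and a strictly positive functional $\varphi$ with
$$e^{\gamma L}S_L^{\kappa_0}\to\varphi(\cdot)e_0\quad\text{in operator norm, as }L\to\infty.\tag{6.1}$$
Since $\Gamma(1)$ has an exponential moment, $e_0\le CS_1^{\kappa_0}1$ decays exponentially and lies in $L^2$. By time reversal of $\Gamma$, the adjoint of $S_L^\kappa$ is conjugate to $S_L^\kappa$ under $x\mapsto-x$. Its norms on $L^1$ and $C_0$ therefore agree, and they bound its norm on $L^2$. So $-\gamma$ is the largest real eigenvalue of the generator on $L^2$. The transform $f\mapsto\int e^{iyx}f(x)\,dx$ turns this generator into $\mathcal H_{\kappa_0}$.

We next claim that, as $L\to\infty$ and $\kappa\to\kappa_0$,
$$\sup_{\mathbb R}S_L^\kappa\chi\le e^{-\gamma L+o(L)},\qquad\inf_{[0,1]}S_L^\kappa\chi\ge e^{-\gamma L+o(L)}.\tag{6.2}$$
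Fix $\varepsilon>0$ and a continuous, compactly supported $f$ with $0\le f\le\chi$ and $f>0$ on $[0,1]$. By (6.1), for some $L_0$ and all $L\in[L_0,2L_0]$,
$$\|S_L^{\kappa_0}\|<e^{(\varepsilon-\gamma)L},\qquad S_L^{\kappa_0}f>e^{-(\varepsilon+\gamma)L}f\ \text{ on the support of }f .$$
By continuity these inequalities persist for $\kappa$ near $\kappa_0$. Iterating them gives (6.2).

**Step 2: the right half-line.** We show that, as $b\to\infty$ and $\lambda\to\lambda_0$,
$$\log Ee^{-\lambda A_+}=-\frac{\lambda b^3}{3(1+\lambda)}-\frac{\gamma b}{\kappa_0}+o(b).\tag{6.3}$$
Let $\kappa=1+\lambda$, $b_1=\lambda b/\kappa$ and $\mu_b(dt)=\{\int e^{-\lambda bm}\varrho_m(t)\,dm\}\,dt$. Apply (G1) and Lemma 2.2 on $[0,b]$, and split the path at time $b_1$. This gives
$$Ee^{-\lambda A_+}=e^{-\lambda b^3/(3\kappa)}\int S^\kappa_{b/\kappa}\chi\,d\tilde\mu_b,$$
where, with $\tau=t+\Gamma$,
$$\tilde\mu_b(O)=e^{q(0)b_1}\int E\Big[\exp\Big\{-\int_0^{b_1}\big(\tau^2+2\kappa(b_1-s)\tau\big)ds\Big\};\ \tau(b_1)\in O\Big]\mu_b(dt).$$
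Dropping $\tau^2$ and using $q(+\infty)=0$, we get
$$\tilde\mu_b(\mathbb R)\le(\lambda b)^{-1}\exp\int_0^{b_1}q(\kappa s^2)\,ds=e^{o(b)} .$$
Keeping only paths without jumps and using $\mathrm{Ai}'(z)/\mathrm{Ai}(z)\sim-\sqrt z$, we get
$$\tilde\mu_b([0,1])\ge\int_0^1e^{-Cb^2t}\mu_b(dt)\ge\int_0^\infty e^{-\lambda bm}\frac{\mathrm{Ai}(Cb^2+m)}{\mathrm{Ai}(Cb^2)}\,dm-e^{-Cb^2}\ge\frac cb .$$
Now (6.3) follows from (6.2).

From here on $\lambda=\lambda_0$ and $\kappa=\kappa_0$. To see that $\gamma>0$, note that $Ee^{-\lambda A_+^0}=e^{-\lambda b^3/(3\kappa)}$. Under the measure tilted by $e^{-\lambda A_+^0}$, the process $\tilde B=B-h_b$ has the original law of $B$, and
$$A_+-A_+^0\ge\frac1\kappa\sum_{j=1}^{\lfloor b\rfloor}\int_{j-1}^j\max_{j-1\le s\le j}\Big\{\tilde B(t)-\tilde B(s)-\frac{(s-t)^2}\kappa\Big\}dt .$$
The summands are i.i.d. and positive. So $Ee^{-\lambda A_+}\le e^{-\lambda b^3/(3\kappa)-c\lfloor b\rfloor}$, which gives $\gamma>0$.

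**Step 3: the left half-line.** Apply (G1) and Lemma 2.2 on $[-b,0]$. With $\tau(s)=t+\Gamma(s+b)$,
$$Ee^{\lambda A_-}=e^{q(0)b}\iint e^{2\sigma m}\varrho_m(t)\,E\Big[\exp\Big\{\int_{-b}^0\big(2(1-\lambda)s\tau-\tau^2\big)ds\Big\}\chi(\tau(0))\Big]dt\,dm .$$
We have $-\tau^2\le\sigma^2-2\sigma\tau$. The function $(1-\lambda)s-\sigma$ decreases and has integral zero on $[-b,0]$, while $\tau$ increases. So the integral in the exponent is at most $b\sigma^2$.

By (G3), $\chi(t)\le C\sigma e^{2\sigma^3/3-\sigma^2t}$ for $t\ge0$ and $\sigma\ge1$. Hence
$$Ee^{\lambda A_-}\le C\sigma\,e^{b\sigma^2+2\sigma^3/3+bq(\sigma^2)}\int_0^\infty e^{2\sigma m}\frac{\mathrm{Ai}(\sigma^2+m)}{\mathrm{Ai}(\sigma^2)}\,dm .$$
Since $\log\mathrm{Ai}(z)=-\frac23z^{3/2}+O(\log z)$, the last integral is at most $\exp\{4\sigma^3/3+O(\log\sigma)\}$. As $b+2\sigma=\lambda b$, we obtain
$$e^{\lambda b\sigma^2}=Ee^{\lambda A_-^0}\le Ee^{\lambda A_-}\le e^{\lambda b\sigma^2+o(b)}.$$
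By (6.3), (3.1) and independence of the two halves of $B$,
$$Ee^{\lambda Q(b)}=e^{-\gamma b/\kappa+o(b)},\qquad Ee^{\lambda(A_-^0-A_+)}=e^{-\gamma b/\kappa+o(b)}.\tag{6.4}$$

**Step 4: the upper bound.** Fix $\delta>0$. By Lemma 3.2(1), outside a negligible event, $R^+(0)>x$ implies that $Q$ attains its maximum in $[(b_0-\delta)r,(b_0+\delta)r]$ and that $|Q'|\le Cr^2$ there. Then $Q(b)>x-1$ at one of $O(x)$ fixed grid points in this interval. Markov's inequality and (6.4) give, on letting $\delta\downarrow0$,
$$\log P\{R^+(0)>x\}\le-\lambda x-\gamma b_0r/\kappa+o(r).$$

**Step 5: the lower bound.** Take $b=b_0r$ and $Y=A_-^0-A_+$, so that $Y\le R^+(0)$. Let $\tilde P$ be the measure tilted by $e^{\lambda Y}$. Under $\tilde P$, the variables $A_-^0$ and $A_+$ are independent. The first is normal, with variance $2b^2\sigma$ and mean $x+b^3/(3\kappa^2)$.

For fixed real $u$, apply (6.3) at $\lambda$ and at $\lambda+u/b$. This gives
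$$\log\tilde E\exp\Big\{-\frac ub\Big(A_+-\frac{b^3}{3\kappa^2}\Big)\Big\}\le Cu^2b+o(b).$$
By Markov's inequality with small $u$ of either sign, $A_+=b^3/(3\kappa^2)+o(b^2)$ in $\tilde P$-probability. Conditioning on $A_+$ and using the normal density of $A_-^0$, we get $\tilde P\{x<Y\le x+1\}\ge e^{-o(b)}$. Therefore, by (6.4),
$$P\{R^+(0)>x\}\ge e^{-\lambda(x+1)}\,Ee^{\lambda Y}\,\tilde P\{x<Y\le x+1\}\ge e^{-\lambda x-\gamma b_0r/\kappa+o(r)}.$$
Since $P\{\mathbb D>2x\}=2P\{R^+(0)>x\}$ and $b_0/\kappa=\lambda^{-1}\kappa^{-1/3}$, the theorem follows. ∎

## 7. Appendix B

*Proof of Theorem 4.1.* Write $\lambda=\lambda_0$. By (3.6) and the monotonicity of $p$ in each argument, $\pi(x+y)/\pi(x)\to e^{-\lambda y}$, locally uniformly in $y$. So $x_N=\sup\{x:N\pi(x)\ge1\}$ satisfies
$$N\pi(x_N)\to1,\qquad x_{N'}-x_N\to0\ \text{ if }N\to\infty\text{ and }N'/N\to1.\tag{7.1}$$
By (3.7) and Theorem 3.1, $2x_N$ has the expansion stated for $\beta(N)$. Put $x=x_{N_n}\sim\log n/(3\lambda)$ and $r=x^{1/3}$. We shall prove that
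$$P\Big\{\sup_{t\in I}\log\ell_n(t,\psi_0(t))\le x+y\Big\}\to\exp(-e^{-\lambda y}).\tag{7.2}$$

**Step 1: blocks.** Let
$$c_n(t)=\Big\{\frac{2v(\psi_0(t))}{ng(t)\psi_0'(t)^2}\Big\}^{1/3},$$
so that $N_n=\int_Idt/c_n(t)$ and $rc_n(t)$ is of exact order $\delta_n$. Choose $\rho$ with $P\{\|w_x\|>\rho\}\le e^{-2\lambda x}$ for large $x$. Choose $K\ge2$ as in (3.3), and so large that $Krc_n(t)$ and $Krc_n(t)\psi_0'(t)$ exceed $2C\delta_n$ on $I$, with $C$ from Lemma 4.1.

Fix $L>0$. Starting from the left endpoint $t_1$ of $I$, set
$$t_{j+1}=t_j+(L+8K)rc_j,\qquad c_j=c_n(t_j).$$
The number of blocks $[t_j,t_{j+1}]$ meeting $I$ is asymptotic to $N_n/\{(L+8K)r\}$. Write $\theta_j=\psi_0(t_j)$, $\psi_j'=\psi_0'(t_j)$ and $g_j=g(t_j)$.

**Step 2: strong approximation.** The Komlós–Major–Tusnády theorem [13] approximates a centred empirical distribution function by $n^{-1/2}$ times a time-changed Brownian bridge. The uniform error is $O(\log n/n)$, with probability tending to one. We apply it to the sample in Example 1.1, and to the variables $(2\Delta_i-1)T_i$ in Example 1.2. In the latter case we write $C_n=(1-a)\mathbb V_n-a(\mathbb G_n-\mathbb V_n)$.

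Uniformly in $j$, and for $s-t_j$ and $a-\theta_j$ of order $\delta_n$, we get
$$C_n(a,s)-C_n(a,t_j)=\int_{t_j}^s(\psi_0-a)\,dG+n^{-1/2}\sum_ie_{ij}\{W_i(\Sigma_i(s))-W_i(\Sigma_i(t_j))\}+O(\delta_n^{5/2}).$$
In Example 1.1 there is one Brownian motion, with $\Sigma_1=F_0$ and $e_{1j}=-1$. In Example 1.2 there are two independent ones, with
$$d\Sigma_1=F_0\,dG,\quad d\Sigma_2=(1-F_0)\,dG,\quad e_{1j}=1-\theta_j,\quad e_{2j}=-\theta_j .$$
The error term contains the linear part of the bridge and the effect of replacing $a$ by $\theta_j$ in the coefficients. In both models $\sum_ie_{ij}^2\Sigma_i'(t_j)=g_jv(\theta_j)$.

Replace $\psi_0$, $G$ and $\Sigma_i$ by their tangents at $t_j$. By (C) and Lévy's modulus of continuity, this costs $O(\delta_n^2n^{-\eta})$ for some $\eta>0$. Thus, for $a,s=O(r)$ and $\bar a=\theta_j+\psi_j'c_ja$,
$$C_n(\bar a,t_j+c_js)-C_n(\bar a,t_j)=\tfrac12g_j\psi_j'c_j^2\,\{B_j(s)+s^2-2as+O(n^{-\eta})\},$$
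after decreasing $\eta$. Each $B_j$ has the law of $B$. For large $n$, the restrictions of the $B_j$ to $[-3Kr,(L+3K)r]$ use disjoint increments of the $W_i$, so they are independent.

Lemma 4.1 and the choice of $K$ allow us to truncate $R_n$ in the same way as $R_{Kr}$. Also $ng_j\psi_j'^2c_j^3=2v(\theta_j)$ and $v(\bar a)/v(\theta_j)=1+O(\delta_n)$. Since the range of integration has length $O(r)$, Lemma 4.1(4) gives, with probability tending to one,
$$\log\ell_n(t_j+c_jt,\ \theta_j+\psi_j'c_j\theta)=R_{Kr}(t,\theta;B_j)+o(1).\tag{7.3}$$
This holds uniformly in $j$, in the points of block $j$ that lie in $I$, and in $|\theta-t|\le Kr$.

The true value $\psi_0(t_j+c_jt)$ corresponds to $\theta=t+O(n^{-\eta})$, and replacing this by $\theta=t$ costs $O(r^2n^{-\eta})$. By (3.3) and stationarity, $R_{Kr}$ equals $R$ on all blocks, outside an event of probability $O(N_ne^{-2\lambda x})\to0$.

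**Step 3: the Gumbel limit.** The variables $\sup_{0\le t\le Lr}R_{Kr}(t,t;B_j)$ are i.i.d. By (3.3), (3.6) and (7.1), each exceeds $x+y$ with probability asymptotic to $Lre^{-\lambda y}/N_n$. So the probability that none does tends to
$$\exp\Big\{-\frac L{L+8K}\,e^{-\lambda y}\Big\}.$$
By (3.6) and a union bound, the remaining parts of the blocks contribute a probability of at most $8Ke^{-\lambda y}/(L+8K)+o(1)$. The last, possibly incomplete, block contributes $o(1)$. Since $K$ does not depend on $L$, we can let $L\to\infty$ and obtain (7.2).

The same blocking applied directly to $R$ gives $P\{\sup_{[0,N]}R\le x_N+y\}\to\exp(-e^{-\lambda y})$. Hence
$$\beta(N)=2x_N+o(1),\qquad d_\alpha(N)=2x_N-\frac2\lambda\log\{-\log(1-\alpha)\}+o(1).$$
With (7.1) and (7.2), this proves (i) and the first part of (ii).

Let $u(N)$ be the value (4.1) with $N$ in place of $\hat N_n$. By (3.6), $u(\hat N_n)=u(N_n)+o_p(1)$. Since $2^{-2/3}\lambda z_0=1.493\ldots<3/2$, (3.7) gives
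$$\limsup_{N\to\infty}N\pi(u(N)/2)\le-\log(1-\alpha).$$
Thus $u(N)\ge d_\alpha(N)-o(1)$, which proves the second part of (ii).

**Step 4: the width.** Both critical values are $2x\{1+o_p(1)\}$. The function $\theta\mapsto\log\ell_n(t,\theta)$ is convex and vanishes at $\hat\psi_n(t)$. So Lemma 4.1(2) and (3) show that the maximal width is $O_p(\delta_n)$.

For fixed $t$, use (7.3) with a single block starting at $t$. Since $w_x\to0$ in probability and $Z(a,0;0)=-a|a|$, (3.2) gives, for $|\theta|\le2$,
$$x^{-1}\log\ell_n\big(t,\ \psi_0(t)+\psi_0'(t)c_n(t)r\theta\big)\to|\theta|^3/3$$
in probability. By convexity, the endpoints of the band lie at distance $\{1+o_p(1)\}\psi_0'(t)c_n(t)(3x)^{1/3}$ on either side of $\psi_0(t)$. As $3x\sim\log n/\lambda$, this proves (iii). ∎

## References

[1] Banerjee, M. (2007). Likelihood based inference for monotone response models. *Ann. Statist.* 35, 931–956.

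[2] Banerjee, M. and Wellner, J. A. (2001). Likelihood ratio tests for monotone functions. *Ann. Statist.* 29, 1699–1731.

[3] Denisov, I. V. (1984). A random walk and a Wiener process near a maximum. *Theory Probab. Appl.* 28, 821–824.

[4] Deuschel, J.-D. and Stroock, D. W. (1989). *Large Deviations*. Academic Press.

[5] Dümbgen, L. (2003). Optimal confidence bands for shape-restricted curves. *Bernoulli* 9, 423–449.

[6] Durot, C., Kulikov, V. N. and Lopuhaä, H. P. (2012). The limit distribution of the $L_\infty$-error of Grenander-type estimators. *Ann. Statist.* 40, 1578–1608.

[7] Engel, K.-J. and Nagel, R. (2006). *A Short Course on Operator Semigroups*. Springer.

[8] Groeneboom, P. (1985). Estimating a monotone density. In *Proceedings of the Berkeley Conference in Honor of Jerzy Neyman and Jack Kiefer*, Vol. II, 539–555.

[9] Groeneboom, P. (1989). Brownian motion with a parabolic drift and Airy functions. *Probab. Theory Related Fields* 81, 79–109.

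[10] Groeneboom, P. (2011). Vertices of the least concave majorant of Brownian motion with parabolic drift. *Electron. J. Probab.* 16. arXiv:1011.0028.

[11] Groeneboom, P. and Jongbloed, G. (2015). Nonparametric confidence intervals for monotone functions. *Ann. Statist.* 43, 2019–2054. arXiv:1407.3491.

[12] Hooghiemstra, G. and Lopuhaä, H. P. (1998). An extremal limit theorem for the argmax process of Brownian motion minus a parabolic drift. *Extremes* 1, 215–240.

[13] Komlós, J., Major, P. and Tusnády, G. (1975). An approximation of partial sums of independent RV's, and the sample DF. I. *Z. Wahrsch. Verw. Gebiete* 32, 111–131.

[14] Menon, G. and Srinivasan, R. (2010). Kinetic theory and Lax equations for shock clustering and Burgers turbulence. *J. Stat. Phys.* 140. arXiv:0909.4036.

[15] Robertson, T., Wright, F. T. and Dykstra, R. L. (1988). *Order Restricted Statistical Inference*. Wiley.
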